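\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfA}{\mathfrak{A}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\sHom}{\mathcal{H}\!\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

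\numberwithin{equation}{section}

\title[Algebraic spaces as quotients by finite groups]{Algebraic spaces as quotients of schemes by finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Noetherian algebraic space is the quotient of a scheme by a finite group, which was previously known for normal spaces. The same holds for every quasi-compact algebraic space which is separated, or quasi-separated and of characteristic zero, whereas in each positive characteristic we construct a quasi-compact quasi-separated counterexample. We also prove that every quasi-compact separated algebraic space admits a finite pure cover by a scheme.
\end{abstract}

\maketitle

\section{Introduction}

The simplest way to leave the category of schemes is to divide by a finite group. Hironaka found a smooth proper complex threefold with an involution whose orbit space is not a scheme. On the other hand, by a theorem of Deligne, the quotient of a separated scheme by a finite group always exists as an algebraic space (see \cite[p.~183]{Knu71} and \cite{Ryd13}). It is a folklore question whether, conversely, every algebraic space arises in this way. In this article we answer it.

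We write $X=Y/G$ if there is an affine morphism $\pi\colon Y\to X$ and an action of the finite group $G$ on $Y$ over $X$ such that $\mcO_X\to(\pi_*\mcO_Y)^G$ is an isomorphism. Then $\pi$ is integral and its geometric fibres are the orbits of $G$. The classical result in this direction is the following.

\begin{theorem}[{\cite[Corollaire 16.6.2]{LMB00}, \cite[Proposition 2.3.1]{CLO12}}]\label{thm:normal}
Let $X$ be a normal Noetherian algebraic space. Then $X=Y/G$ for a normal scheme $Y$ and a finite group $G$.
\end{theorem}

This is a standard tool for carrying results over from schemes to algebraic spaces; for instance, it enters the proof of Nagata compactification in \cite{CLO12}. The scheme $Y$ is the normalisation of $X$ in a Galois extension of its function field, and the normality of $X$ is what identifies the invariants with $\mcO_X$. Without normality one knows that $X$ admits a finite surjection from a scheme (\cite[Th\'eor\`eme 16.6]{LMB00}, \cite[Theorem 2.7]{EHKV01}, \cite[Theorem B]{Ryd15}), but these results give no way of recovering $\mcO_X$ from the cover. As far as we know, the question has been open even for reduced proper algebraic spaces over $\mbC$.

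Our first result removes all assumptions on the singularities.

\begin{theorem}\label{thm:main}
Let $X$ be a Noetherian algebraic space. Then $X=Y/\mfS_d$ for some $d$ and some scheme $Y$. Moreover, $Y$ can be chosen so that $Y\to X$ is finite and is an $\mfS_d$-torsor over a dense open subspace of $X$, and so that $Y$ is reduced if $X$ is reduced.
\end{theorem}

Here $\mfS_d$ denotes the symmetric group. Note that $X$ need not be reduced, separated, or excellent, and that $d!$ need not be invertible on it. Together with Artin's algebraisation theorem, this gives a description of Moishezon spaces, that is, of compact complex spaces whose reduced irreducible components all have maximal algebraic dimension.

\begin{corollary}\label{cor:moishezon}
Every Moishezon space is isomorphic to $Y^{\mathrm{an}}/G$, where $Y$ is a proper scheme over $\mbC$ with an action of a finite group $G$.
\end{corollary}

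We now drop the Noetherian hypothesis. Taking invariants does not commute with base change, so away from characteristic zero Noetherian approximation does not reduce the problem to Theorem \ref{thm:main}. Still, the answer is positive under a mild separation assumption.

\begin{theorem}\label{thm:general}
Let $X$ be a quasi-compact quasi-separated algebraic space. Assume that $X$ has affine diagonal (for example, that it is separated), or that $X$ is defined over $\mbQ$. Then $X=Y/G$ for a finite group $G$ and a scheme $Y$ which is finite over $X$.
\end{theorem}

The proof also refines the existence of finite covers by schemes. We call an affine morphism $\pi\colon Y\to X$ \emph{pure} if $\mcO_X\to\pi_*\mcO_Y$ is injective after every base change. Such morphisms share with faithfully flat ones the effectivity of descent for quasi-coherent sheaves (see \cite{Mes00}).

\begin{theorem}\label{thm:pure}
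Let $X$ be a quasi-compact algebraic space with affine diagonal. Then there exist a scheme $Y$ and a finite, finitely presented, pure morphism $Y\to X$.
\end{theorem}

Lastly, we show that in positive characteristic the assumption on the diagonal cannot be omitted from either of these two theorems.

\begin{theorem}\label{thm:counter}
Let $k$ be an algebraically closed field of characteristic $p>0$. There exist a normal two-dimensional algebraic space $X_0$ of finite presentation over $k$ and a (non-Noetherian) square-zero thickening $X_0\subseteq X$ with the following properties.
\begin{enumerate}
\item No finite morphism from a scheme to $X_0$ is pure.
\item The quasi-compact quasi-separated algebraic space $X$ is not of the form $Y/G$ for a scheme $Y$ and a finite group $G$.
\end{enumerate}
\end{theorem}

\subsection{Further discussion}

\subsubsection*{Deligne--Mumford stacks}
Theorems \ref{thm:main}, \ref{thm:general}, and \ref{thm:pure} remain valid for Deligne--Mumford stacks with separated diagonal, and we prove them in this generality. For a stack, the equality $X=Y/G$ means, as before, that $G$ acts on the $\mcO_X$-algebra $\pi_*\mcO_Y$ with invariants $\mcO_X$. Thus $X$ is the relative coarse space of $[Y/G]\to X$. We do not claim that $X$ is isomorphic to $[Y/G]$.

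\subsubsection*{Properties of the cover}
In Theorem \ref{thm:normal} the scheme $Y$ can be taken irreducible when $X$ is. This fails for Theorem \ref{thm:main} (see Example \ref{ex:irreducible}), so no construction inside a Galois extension of the function field can work in general. We do not know whether irreducibility can be achieved when $X$ is of finite type over a field. Nor do we know whether $Y\to X$ can always be taken finitely presented in Theorem \ref{thm:general}.

\subsection{The idea of the proof of Theorems \ref{thm:main} and \ref{thm:general}}
Let $U\to X$ be an \'etale surjection from an affine scheme whose geometric fibres $U_x$ have at most $d$ points. We look for a finite cover $Y\to X$ whose fibre over $x$ is the set of injections $U_x\hookrightarrow\{1,\ldots,d\}$. We think of these as labellings of $U_x$; when a point of $U_x$ escapes to infinity, its label is forgotten. The open part of $Y$ on which a given label is in use is finite over $U$, and so $Y$ is a scheme. The group $\mfS_d$ acts transitively on the fibres, and so $X$ is the orbit space of $Y$ topologically.

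The difficulty is to choose the structure sheaf of $Y$. We take the algebra $B_N$ generated by $d$ copies of the functions on a compactification of $U$ which vanish to order $N$ at infinity. As $N$ grows, the stalks of $B_N$ at $x$ shrink to a product of copies of $\mcO_{X,x}$ indexed by the labellings of $U_x$, and the invariants of this product are $\mcO_{X,x}$. A Noetherian argument shows that a single large $N$ works at all points.

For Theorem \ref{thm:general} we use that \emph{co}invariants do commute with base change. We construct an equivariant $B_N$-module $D$ whose coinvariants are $\mcO_X$, and after a base change we replace $B_N$ by its image in the dual of $D$. To find $D$, we identify linear forms on $B_N$, in the limit over $N$, with families of measures on the sets of labellings. The coinvariants of the sheaf of measures can be computed when the diagonal is affine. To return from the limit to a finite level, we replace $\mfS_d$ by the alternating group, in which the stabilisers of labellings are perfect.

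\section{Preliminaries}

By a \emph{stack} we mean a quasi-compact quasi-separated Deligne--Mumford stack with separated diagonal. Every quasi-compact quasi-separated algebraic space is a stack, and the reader may restrict to this case. A \emph{chart} of a stack $X$ is an \'etale surjection $U\to X$ from an affine scheme. It is representable, separated, and of finite presentation, and it is affine if $X$ has affine diagonal.

Sheaves are taken on the small \'etale site. When $Y\to X$ is affine, we regard quasi-coherent sheaves on $Y$ as $\mcO_X$-modules. The stalk of a quasi-coherent sheaf $F$ at a geometric point $x$ is denoted by $F_x$; it is a module over the strictly henselian local ring $\mcO_{X,x}$. We write $F^G$ and $F_G$ for the invariants and the coinvariants of a finite group $G$. Both commute with taking stalks. Finally, $[d]=\{1,\ldots,d\}$, and $\mfA_d\subseteq\mfS_d$ is the alternating group.

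We use Noetherian approximation in the following form.

\begin{theorem}[{\cite[Theorems C and D]{Ryd15}}]\label{thm:approx}
Let $X$ be a stack over $\Lambda\in\{\mbZ,\mbQ\}$. Then there exists an affine morphism $X\to X_0$ to a stack of finite presentation over $\Lambda$. If $X$ has affine diagonal, then $X_0$ can be chosen to have affine diagonal.
\end{theorem}

\subsection{Coherent sheaves}

\begin{lemma}\label{lem:noetherian}
Let $X$ be a Noetherian stack.
\begin{enumerate}
\item Let $Q_1\supseteq Q_2\supseteq\cdots$ be coherent sheaves such that $\bigcap_N Q_{N,x}=0$ for every geometric point $x$. Then $Q_N=0$ for $N\gg0$.
\item Let $Q\neq0$ be a quasi-coherent sheaf. Then some stalk $Q_x$ contains a non-zero element killed by the maximal ideal of $\mcO_{X,x}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the closed set $\Supp Q_N$ is independent of $N\gg0$. Suppose that it is not empty, and let $x$ lie over one of its generic points. For $N\gg 0$ the modules $Q_{N,x}$ are non-zero and of finite length. Hence they stabilise at a non-zero module, contrary to the assumption. For (2), take $x$ over an associated prime of the module of sections of $Q$ on a chart.
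\end{proof}

\begin{lemma}\label{lem:glue}
Let $(R,\mfm)$ be a Noetherian local ring with punctured spectrum $\Omega$, and let $E\subseteq B$ be finite $R$-modules. Let $\psi\colon E\to R$ and $\varphi^\circ\colon B|_\Omega\to\mcO_\Omega$ be linear maps which agree on $E|_\Omega$. Then for some $a>0$ there exists a linear map $E+\mfm^aB\to R$ which restricts to $\psi$ on $E$ and to $\varphi^\circ$ over $\Omega$.
\end{lemma}
\begin{proof}
By Deligne's formula $\Hom(B|_\Omega,\mcO_\Omega)=\varinjlim_b\Hom_R(\mfm^bB,R)$ (see \cite{Del66}), the map $\varphi^\circ$ is induced by some $\varphi\colon\mfm^bB\to R$. The map $\varphi-\psi$ on $L=E\cap\mfm^bB$ is zero over $\Omega$, so it vanishes on $\mfm^cL$ for some $c$. By the Artin--Rees lemma, $E\cap\mfm^aB\subseteq\mfm^cL$ for some $a>b$. Therefore $\psi$ and $\varphi|_{\mfm^aB}$ glue.
\end{proof}

\subsection{Functions on sets of injections}
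Let $S$ and $L$ be finite sets and let $\Inj(S,L)$ be the set of injections $S\to L$. We call the elements of $L$ \emph{labels}. Let $A$ be an abelian group. The \emph{marginal} of a function $z\colon\Inj(S,L)\to A$ on a subset $S'\subseteq S$ is the function
\[
\Inj(S',L)\to A,\qquad \tau\mapsto\sum_{\sigma|_{S'}=\tau}z(\sigma).
\]
We call $z$ a \emph{cycle} if its marginals on all proper subsets of $S$ vanish. We identify $z$ with the element $\sum_\sigma z(\sigma)\bigotimes_{u\in S}\delta_{\sigma(u)}$ of $A\otimes\bigotimes_{u\in S}\mbZ^L$, where $(\delta_\ell)_{\ell\in L}$ is the standard basis of $\mbZ^L$. A \emph{cube} is a $\mbZ$-valued cycle of the form
\[
\bigotimes_{u\in S}(\delta_{a(u)}-\delta_{b(u)}),
\]
where the $2|S|$ labels $a(u),b(u)$ are pairwise distinct.

Parts (1) and (2) below are weak forms of known results on the homology of chessboard complexes (cf.\ \cite{BLVZ94,SW07}). We give a direct proof.

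\begin{lemma}\label{lem:cubes}
Let $s=|S|$ and assume that $|L|\geq2s^2$.
\begin{enumerate}
\item Every cycle is a combination of cubes with coefficients in $A$.
\item Let $z_{S'}\colon\Inj(S',L)\to A$, for $S'\subsetneq S$, be functions compatible with taking marginals. Then they are the marginals of a function $\Inj(S,L)\to A$.
\item If $s\geq1$ and $|L|\geq2s+3$, then the group of cycles has zero coinvariants under the alternating group of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (1) by induction on $s$, the case $s=0$ being trivial. Let $s\geq 1$, and suppose that a cycle $z$ involves only labels from a subset $L'\subseteq L$ with $|L'|>|L|-s$. Then $|L'|\geq2s$ and $|L'|-1\geq2(s-1)^2$. Fix $\ell\in L'$ and write
\[
z=z'+\sum_{u\in S}z_u\otimes\delta_\ell,
\]
where $\delta_\ell$ sits in the factor $u$, and neither $z'$ nor the $z_u$ involve $\ell$. Each $z_u$ is a cycle on $\Inj(S\setminus\{u\},L'\setminus\{\ell\})$, so by induction it is a combination of cubes $c$ with labels in $L'\setminus\{\ell\}$. For each such $c$, choose $\ell'\in L'\setminus\{\ell\}$ which does not occur in $c$, and subtract from $z$ the corresponding multiple of the cube $c\otimes(\delta_\ell-\delta_{\ell'})$. The resulting cycle involves only labels from $L'\setminus\{\ell\}$.

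After doing this $s$ times, we may assume that $z$ avoids $s$ distinct labels $b(u)$, $u\in S$. Then
\[
z=\sum_{z(\sigma)\neq0}z(\sigma)\bigotimes_{u\in S}(\delta_{\sigma(u)}-\delta_{b(u)}).
\]
Indeed, on expanding the right hand side, the terms other than $z$ are, up to sign, proper marginals of $z$ tensored with some of the $\delta_{b(u)}$. This proves (1).

For (2), list the proper subsets of $S$ in order of increasing size, and let $S'$ be the first one with $z_{S'}\neq0$. Then $z_{S'}$ is a cycle, hence a combination of cubes $c$. Replace each $c$ by $c\otimes\bigotimes_{u\in S\setminus S'}\delta_{\tau(u)}$, where the $\tau(u)$ are distinct labels not occurring in $c$. We get a function on $\Inj(S,L)$ whose marginal on $S'$ is $z_{S'}$ and whose marginals on the subsets not containing $S'$ vanish. Subtracting its marginals from the given family makes the family zero on $S'$ and on all earlier subsets, and we conclude by induction along the list.

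For (3), write a cube as $c=(\delta_a-\delta_b)\otimes c'$ and pick distinct labels $a',\ell,\ell'$ which do not occur in it. For the even permutation $g=(a\,b)(\ell\,\ell')$ we have
\[
c=(1-g)\big((\delta_a-\delta_{a'})\otimes c'\big).
\]
Now apply (1).
\end{proof}

\section{Galois closures of \'etale charts}\label{s:closure}

Throughout this section, $X$ is a non-empty Noetherian stack, $U\to X$ is a chart, $n$ is the maximal number of points in a geometric fibre of $U\to X$, and $d\geq n$ is an integer.

We combine two classical constructions. The first one forms a Galois closure out of ordered tuples of points of a fibre (cf.\ \cite[Lemma 21]{Kol12} and \cite{BS14}). The second one is pinching (\cite[Theorem 6.1]{Art70}, \cite{Fer03}).

\subsection{Ordered tuples}
By Zariski's main theorem (\cite[Th\'eor\`eme 16.5]{LMB00}), $U$ is open in a stack $\overline U$ which is finite over $X$. We replace $\overline U$ by $\overline U\sqcup X$ and call the added copy of $X$ the \emph{section at infinity}. Let $I\subseteq\mcO_{\overline U}$ be the radical ideal of $\overline U\setminus U$.

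Given a geometric point $x$ of $X$, we always write $(R,\mfm)$ for $\mcO_{X,x}$ and $T$ for the fibre of $U\to X$ over $x$. Thus $1\leq|T|\leq n$. The finite $R$-algebra $(\mcO_{\overline U})_x$ is a product of local rings, and those whose closed point lies in $U$ are finite \'etale over $R$, hence equal to $R$. Therefore
\begin{equation}\label{eq:local}
(\mcO_{\overline U})_x=R^T\times R^\flat,\qquad I_x=R^T\times I^\flat,\qquad U_R=(T\times\Spec R)\sqcup U^\flat,
\end{equation}
where $I^\flat$ is contained in the Jacobson radical of the finite $R$-algebra $R^\flat$, and $U^\flat$ lies over the punctured spectrum of $R$.

Let $P=\overline U\times_X\cdots\times_X\overline U$ be the product of $d$ factors, with projections $\pr_i$. The group $\mfS_d$ acts on $\mcO_P$ so that $g\circ\pr_i^*=\pr_{g(i)}^*$. Let $Z\subseteq P$ be the subset whose geometric points over $x$ are the tuples $(y_1,\ldots,y_d)$ in which every element of $T$ occurs exactly once.

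\begin{lemma}\label{lem:Z}
The subset $Z$ is closed. If $\mfa\subseteq\mcO_P$ is its radical ideal, then $\mcO_X\to\mcO_P/\mfa^r$ is injective for $r\gg0$, and for $r=1$ when $X$ is reduced.
\end{lemma}
\begin{proof}
The graph $U\to U\times_X\overline U$ is an open immersion since $U\to X$ is \'etale, and a closed immersion since $\overline U\to X$ is separated. Hence the loci $\{u=y_i\}$ are open and closed in $U\times_XP$. So is the set of points which do not lie on exactly one of these loci. Its image under the \'etale map $U\times_XP\to P$ is open, and this image is $P\setminus Z$.

Fix $x$ and choose $\sigma\in\Inj(T,[d])$. Define a section of $P_R\to\Spec R$ by putting the section $u\in T$ from \eqref{eq:local} in the position $\sigma(u)$, and the section at infinity in all other positions. It sends the closed point to $Z$. In particular $Z\to X$ is surjective, which settles the reduced case. In general, the section gives an $R$-algebra map $(\mcO_P)_x\to R$ taking $\mfa_x$ into $\mfm$. Thus the kernel of $R\to(\mcO_P/\mfa^r)_x$ is contained in $\mfm^r$, and we conclude by Krull's intersection theorem and Lemma \ref{lem:noetherian}(1).
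\end{proof}

We fix such an $r$, taking $r=1$ if $X$ is reduced, and set $C=\mcO_P/\mfa^r$. This is a coherent $\mcO_X$-algebra containing $\mcO_X$, with an action of $\mfS_d$.

\subsection{Pinching at infinity}

\begin{definition}
For $N\geq1$, let $B_N\subseteq C$ be the $\mcO_X$-subalgebra generated by the images of the maps $\pr_i^*\colon I^N\to C$ for $i\in[d]$. We set $Y_N=\Spec_XB_N$.
\end{definition}

The $B_N$ form a decreasing sequence of coherent $\mfS_d$-stable subalgebras of $C$. They all contain the following idempotents. Let $X'\to X$ be \'etale and let $u$ be a section of $U$ over $X'$. Its image is open and closed in $\overline U_{X'}$, and the corresponding idempotent is a section of $I^N$. Let $e_{u,i}\in B_N(X')$ be its image under $\pr_i^*$. Given a family $S$ of pairwise disjoint sections of $U$ over $X'$, we put
\[
e_\sigma=\prod_{u\in S}e_{u,\sigma(u)}\qquad\text{for }\sigma\in\Inj(S,[d]).
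\]
Identities between idempotents of $C$ can be checked at the points of $Z$. Hence the $e_\sigma$ are orthogonal, and
\begin{equation}\label{eq:idempotents}
\sum_\sigma e_\sigma=1,\qquad \sum_{\sigma|_{S'}=\tau}e_\sigma=e_\tau,\qquad ge_\sigma=e_{g\circ\sigma}
\end{equation}
for $S'\subseteq S$, $\tau\in\Inj(S',[d])$, and $g\in\mfS_d$. At a geometric point $x$ we can take $S=T$, and we define
\[
E_x=\sum_{\sigma\in\Inj(T,[d])}Re_\sigma\subseteq C_x.
\]

\begin{proposition}\label{prop:closure}
Let $N\geq1$ and let $x$ be a geometric point of $X$.
\begin{enumerate}
\item The stack $Y_N$ is a scheme.
\item $E_x$ is a subalgebra of $B_{N,x}$, and the $e_\sigma$ form an $R$-basis of it.
\item For every $a>0$ we have $B_{N',x}\subseteq E_x+\mfm^aB_{N,x}$ for $N'\gg0$.
\item If $|T|=d$, then $B_{N,x}=E_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U^+$ be the relative spectrum of the subalgebra $\mcO_X+I^N\subseteq\mcO_{\overline U}$. Since $I^N$ is an ideal in both algebras, $\overline U\to U^+$ is an isomorphism over the complement of the zero locus of $I^N$. This identifies $U$ with an open substack of $U^+$ whose preimage in $\overline U$ is $U$. The maps $\pr_i^*$ define morphisms $p_i\colon Y_N\to U^+$, which are finite because both sides are finite over $X$. Thus the open substack $p_i^{-1}(U)$ of $Y_N$ is finite over $U$, and so it is an affine scheme. Every point of $Z$ has a coordinate in $U$, as $U\to X$ is surjective. Since $Z\to Y_N$ is surjective, the $p_i^{-1}(U)$ cover $Y_N$. This proves (1).

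For (2), the annihilator of $e_\sigma$ in $R$ does not depend on $\sigma$, because $\mfS_d$ permutes the $e_\sigma$ transitively. It therefore kills $\sum_\sigma e_\sigma=1$, and so it is zero by the injectivity of $R\to C_x$. The rest follows from the orthogonality of the $e_\sigma$.

For (3), choose $c$ with $(I^\flat)^c\subseteq\mfm R^\flat$. If $N'\geq N+ac$, then \eqref{eq:local} gives
\[
I_x^{N'}\subseteq(R^T\times0)+\mfm^aI_x^N.
\]
The map $\pr_i^*$ sends $R^T\times0$ to $\sum_{u\in T}Re_{u,i}$, which lies in $E_x$ by \eqref{eq:idempotents}. Hence the subalgebra $E_x+\mfm^aB_{N,x}$ contains the generators of $B_{N',x}$.

If $|T|=d$, then all the coordinates of a point of $Z$ over $x$ lie in $T$, so the local ring of $P_R$ at such a point is $R$. Hence $C_x=E_x$, which implies (4).
\end{proof}

\begin{proposition}\label{prop:invariants}
We have $B_N^{\mfS_d}=\mcO_X$ for $N\gg0$.
\end{proposition}
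\begin{proof}
The sheaves $Q_N=B_N^{\mfS_d}/\mcO_X$ form a decreasing sequence of coherent subsheaves of $C/\mcO_X$. By Proposition \ref{prop:closure}(3) and Krull's intersection theorem for the module $C_x/E_x$, we have
\[
\bigcap_NB_{N,x}\subseteq\bigcap_a(E_x+\mfm^aC_x)=E_x.
\]
By Proposition \ref{prop:closure}(2), $E_x$ is the permutation module of a transitive $\mfS_d$-set, and so $E_x^{\mfS_d}=R$. Thus $\bigcap_NQ_{N,x}=0$ for every $x$, and Lemma \ref{lem:noetherian}(1) applies.
\end{proof}

\section{Measures and coinvariants}\label{s:measures}

In this section we construct the module needed for Theorem \ref{thm:general}. We keep the notation of Section \ref{s:closure}, assume in addition that $X$ is of finite presentation over $\mbZ$ and has affine diagonal, and set
\[
d=2n^2+5,\qquad G=\mfA_d,\qquad D_N=\sHom_{\mcO_X}(B_N,\mcO_X).
\]
The sheaf $D_N$ is a coherent $G$-equivariant $B_N$-module, and evaluation at $1$ is a $G$-invariant $\mcO_X$-linear map $\varepsilon\colon D_N\to\mcO_X$. For $N'\geq N$, the restriction map $D_N\to D_{N'}$ is $G$-equivariant, $B_{N'}$-linear, and compatible with $\varepsilon$.

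\subsection{The sheaf of measures}
For $0\leq s\leq n$, let $U_s$ be the open and closed part of the $s$-fold fibre product of $U$ over $X$ which parametrises tuples of pairwise distinct points. In particular $U_0=X$. The morphisms $U_s\to X$ are affine and \'etale. An injection $\iota\colon[t]\to[s]$ induces a projection $p_\iota\colon U_s\to U_t$.

\begin{definition}
A \emph{measure} over $X'\to X$ is a collection $\mu=(\mu_s)_{0\leq s\leq n}$ of functions
\[
\mu_s\colon\Inj([s],[d])\to\Gamma(U_s\times_XX',\mcO)
\]
such that for all injections $\iota\colon[t]\to[s]$ and $\tau\colon[t]\to[d]$ we have
\begin{equation}\label{eq:measure}
\sum_{\sigma\circ\iota=\tau}\mu_s(\sigma)=p_\iota^*\mu_t(\tau).
\end{equation}
We denote by $\mcM$ the sheaf of measures on the \'etale site of $X$, and by $\varepsilon\colon\mcM\to\mcO_X$ the map $\mu\mapsto\mu_0$.
\end{definition}

The sheaf $\mcM$ is the kernel of a linear map between finite direct sums of the $\mcO_X$-modules $\mcO_{U_s}$. Hence it is quasi-coherent and its formation commutes with flat base change. The group $G$ acts on it by permuting the labels.

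The $s$ tautological sections of $U$ over $U_s$ define idempotents $e_\sigma\in B_N(U_s)$ for $\sigma\in\Inj([s],[d])$. By \eqref{eq:idempotents}, a section $\varphi$ of $D_N$ gives rise to the measure $\mu_s(\sigma)=\varphi(e_\sigma)$. This construction is $G$-equivariant and compatible with $\varepsilon$.

\begin{proposition}\label{prop:colimit}
The induced map $\varinjlim_ND_N\to\mcM$ is an isomorphism.
\end{proposition}
\begin{proof}
Let $x$ be a geometric point and let $\Omega$ be the punctured spectrum of $R$. An element $\nu\in\mcM_x$ is a measure over $\Spec R$. Evaluating it on the tuple formed by all the sections in $T$, we get a function $\nu_T\colon\Inj(T,[d])\to R$. By \eqref{eq:local}, the scheme $(U_s)_R$ is a disjoint union of copies of $\Spec R$, indexed by tuples of distinct elements of $T$, and of a part lying over $\Omega$. On the former, the values of $\nu$ are marginals of $\nu_T$. Hence $\nu$ is determined by $\nu_T$ and $\nu|_\Omega$.

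We first prove injectivity. By Lemma \ref{lem:noetherian}(2), it is enough to show that an element of the stalk of the kernel which is killed by $\mfm$ is zero. Represent it by $\varphi\colon B_{N,x}\to R$, with $N$ so large that $\mfm\varphi=0$. Since the associated measure is zero, $\varphi$ vanishes on $E_x$. Thus $\varphi$ vanishes on $E_x+\mfm B_{N,x}$, which contains $B_{N',x}$ for $N'\gg0$ by Proposition \ref{prop:closure}(3). So the class of $\varphi$ is zero.

For surjectivity, it is likewise enough to consider $\nu\in\mcM_x$ whose class in the cokernel is killed by $\mfm$, and to show that this class is zero. By injectivity, $\nu|_\Omega$ is a section of $\varinjlim D_N$ over $\Omega$. As $\Omega$ is Noetherian, it comes from a linear map $\varphi^\circ\colon B_{N,x}|_\Omega\to\mcO_\Omega$ for some $N$. Using Proposition \ref{prop:closure}(2), define $\psi\colon E_x\to R$ by $\psi(e_\sigma)=\nu_T(\sigma)$. These two maps agree on $E_x|_\Omega$, so by Lemma \ref{lem:glue} they are induced by a linear form on $E_x+\mfm^aB_{N,x}$ for some $a$. By Proposition \ref{prop:closure}(3), we can restrict this form to $B_{N',x}$ for $N'\gg0$. The associated measure $\mu$ satisfies $\mu_T=\nu_T$ and $\mu|_\Omega=\nu|_\Omega$. Hence $\mu=\nu$.
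\end{proof}

The next proposition is where we need the diagonal to be affine.

\begin{proposition}\label{prop:coinvariants}
The map $\varepsilon\colon\mcM_G\to\mcO_X$ is an isomorphism.
\end{proposition}
\begin{proof}
Let $X'\to X$ be \'etale with $X'$ an affine scheme. We need to show that $\mcM(X')_G\to\mcO(X')$ is bijective. Write $U_s\times_XX'=\Spec A_s$. The group $\mfS_s$ acts freely on $\Spec A_s$, so $A_s$ is a Galois extension of its ring of invariants, and there exists $\theta\in A_s$ with $\sum_{\gamma\in\mfS_s}\gamma(\theta)=1$ (\cite[Lemma 1.6]{CHR65}). Further, $\mfS_s$ acts semilinearly on the $A_s$-module of functions $\Inj([s],[d])\to A_s$, commuting with $G$. For bijective $\iota$, condition \eqref{eq:measure} says that $\mu_s$ is invariant under this action.

We claim that for $1\leq s\leq n$ every collection $(\mu_0,\ldots,\mu_{s-1})$ satisfying \eqref{eq:measure} can be extended by some $\mu_s$. Pulling the collection back to $U_s$, we get a compatible family of functions $\Inj(S',[d])\to A_s$ indexed by the proper subsets $S'$ of $[s]$. By Lemma \ref{lem:cubes}(2), these are the marginals of a function $\lambda\colon\Inj([s],[d])\to A_s$. The family is $\mfS_s$-invariant, so $\gamma(\lambda)$ has the same proper marginals as $\lambda$ for every $\gamma\in\mfS_s$. Then so does the invariant function
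\[
\mu_s=\sum_{\gamma\in\mfS_s}\gamma(\theta\lambda)=\sum_{\gamma\in\mfS_s}\gamma(\theta)\gamma(\lambda),
\]
which proves the claim.

Let $F^s\subseteq\mcM(X')$ consist of the measures with $\mu_t=0$ for $t<s$. This is a $G$-stable filtration with $F^{n+1}=0$. By the claim, $\varepsilon$ identifies $F^0/F^1$ with $\mcO(X')$, and $F^s/F^{s+1}\simeq K_s^{\mfS_s}$ for $1\leq s\leq n$, where $K_s$ is the module of cycles $\Inj([s],[d])\to A_s$. The map
\[
K_s\to K_s^{\mfS_s},\qquad z\mapsto\sum_{\gamma\in\mfS_s}\gamma(\theta z)
\]
is $G$-equivariant, and it is surjective because it is the identity on $K_s^{\mfS_s}$. Since $(K_s)_G=0$ by Lemma \ref{lem:cubes}(3), we get $(F^s/F^{s+1})_G=0$ for $s\geq1$. Coinvariants are right exact, so $(F^1)_G=0$ and $(F^0)_G\simeq\mcO(X')$.
\end{proof}

For a $G$-equivariant coherent sheaf $D$ with an invariant map $\varepsilon\colon D\to\mcO_X$, we set
\[
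\Delta(D)=\ker(\varepsilon\colon D_G\to\mcO_X).
\]

\begin{corollary}\label{cor:limit}
The map $\varepsilon\colon D_N\to\mcO_X$ is surjective for $N\gg0$. For every $N$, the map $\Delta(D_N)\to\Delta(D_{N'})$ is zero for $N'\gg0$.
\end{corollary}
\begin{proof}
By the two propositions, $\varinjlim(D_N)_G\simeq\mcO_X$, and so $\varinjlim\Delta(D_N)=0$. Both assertions follow, as $X$ is Noetherian and the sheaves are coherent.
\end{proof}

\subsection{Descending to a finite level}

\begin{proposition}\label{prop:module}
There exist $N\geq1$, a coherent $G$-equivariant $B_N$-module $D$, and a $G$-invariant $\mcO_X$-linear map $\varepsilon\colon D\to\mcO_X$ which induces an isomorphism $D_G\simeq\mcO_X$.
\end{proposition}
\begin{proof}
By the dimension of a closed subset of $X$ we mean that of its preimage in $U$, the empty set having dimension $-1$. Set $h=\dim U+1$. By Corollary \ref{cor:limit}, we can choose $N_0<N_1<\cdots<N_h$ such that $\varepsilon$ is surjective on $D_{N_0}$ and the maps $\Delta(D_{N_{i-1}})\to\Delta(D_{N_i})$ are zero. We show by descending induction on $0\leq i\leq h$ that there is a coherent $G$-stable $\mcO_X$-submodule $D\subseteq D_{N_h}$ such that
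\begin{itemize}
\item $D$ contains the image of $D_{N_i}$,
\item $D$ is stable under $B_N$ for some $N\geq N_h$, and
\item $\dim\Supp\Delta(D)<i$.
\end{itemize}
For $i=h$ we take $D=D_{N_h}$, and the case $i=0$ gives the proposition. Let $D$ and $N$ be as above for some $i\geq1$.

\medskip
\noindent\textbf{Step 1.} We construct a smaller module $D''$.

Let $D'\subseteq D$ be the image of $D_{N_{i-1}}$. It is stable under $G$ and $B_N$. The map $(D_{N_{i-1}})_G\to D_G$ factors through $(D_{N_i})_G$, and so it kills $\Delta(D_{N_{i-1}})$. Therefore
\begin{equation}\label{eq:image}
\varepsilon\colon\operatorname{im}(D'\to D_G)\to\mcO_X\quad\text{is an isomorphism.}
\end{equation}
Let $Q$ be the cokernel of $D'\to D_G$ and let $q\colon D\to Q$ be the projection. By \eqref{eq:image}, we have $Q\simeq\Delta(D)$.

Choose a geometric point over each generic point of $\Supp Q$. At each of these finitely many points $x$, the module $Q_x$ is killed by some power $\mfm^a$. By Proposition \ref{prop:closure}(3), there is $N'\geq N$ such that
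\begin{equation}\label{eq:small}
E_x\subseteq B_{N',x}\subseteq E_x+\mfm^aB_{N,x}
\end{equation}
at all of them. Let $D''$ be the kernel of the map
\[
D\to\sHom_{\mcO_X}(B_{N'},Q),\qquad z\mapsto\big(b\mapsto q(bz)\big).
\]
It is coherent and stable under $G$ and $B_{N'}$. It contains $D'$, and it coincides with $D$ outside $\Supp Q$. In particular, $\Supp\Delta(D'')\subseteq\Supp Q$. Thus $D''$ satisfies the three conditions for $i-1$, provided that $\Delta(D'')_x=0$ at each of the chosen points $x$.

\medskip
\noindent\textbf{Step 2.} We show that $\Delta(D'')_x=0$.

Since $\mfm^aQ_x=0$, it follows from \eqref{eq:small} that
\begin{equation}\label{eq:stalk}
D''_x=\{z\in D_x\mid q(e_\sigma z)=0\text{ for all }\sigma\in\Inj(T,[d])\}.
\end{equation}
As $d-|T|\geq5$, the group $G$ acts transitively on $\Inj(T,[d])$, and the stabiliser $H\simeq\mfA_{d-|T|}$ of a fixed $\sigma$ is perfect. Hence the augmentation ideal $J\subseteq\mbZ[H]$ satisfies $J/J^2\simeq H^{\mathrm{ab}}=0$.

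Write $e=e_\sigma$. Every $G$-equivariant $E_x$-module $M$ is induced from the $H$-module $eM$, and so $M_G=eM/JeM$. We apply this to $D'_x\subseteq D''_x\subseteq D_x$. First, we get $Q_x=eD_x/(eD'_x+JeD_x)$, and so \eqref{eq:stalk} yields
\[
eD''_x=eD'_x+JeD_x.
\]
Since $J^2=J$, this implies $JeD''_x=JeD_x$. Therefore
\[
(D''_x)_G=(eD'_x+JeD_x)/JeD_x=\operatorname{im}\big(D'_x\to(D_x)_G\big),
\]
and $\varepsilon$ maps this module isomorphically onto $R$ by \eqref{eq:image}.
\end{proof}

\section{Proofs of the main theorems}

In the proofs of Theorems \ref{thm:main}, \ref{thm:general}, and \ref{thm:pure} we allow $X$ to be a stack, which we may assume to be non-empty.

\subsection{Noetherian spaces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first choose a chart of constant generic degree. Start with any chart $U\to X$ and let $n_\eta$ be its degree over a generic point $\eta$ of $X$. Choose pairwise disjoint affine open neighbourhoods of the generic points of $U$, and let $U_\eta$ be the union of those which correspond to points over $\eta$. Let $d$ be a common multiple of the $n_\eta$, and add to $U$ the disjoint union of $d/n_\eta-1$ copies of $U_\eta$ for every $\eta$. The new chart has degree $d$ over every generic point. By \eqref{eq:local}, the number of points in a geometric fibre cannot drop under generisation. Hence all the fibres have at most $d$ points. The locus $X^\circ$ where they have exactly $d$ points is dense. It is also open, being the image of the \'etale $X$-scheme of $d$-tuples of distinct points of $U$.

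Apply Section \ref{s:closure} with this $U$ and $d$, and set $Y=Y_N$ for $N\gg0$. Then $Y$ is finite over $X$, it is a scheme by Proposition \ref{prop:closure}(1), and $X=Y/\mfS_d$ by Proposition \ref{prop:invariants}. At a geometric point $x$ of $X^\circ$, Proposition \ref{prop:closure}(2) and (4) show that $B_{N,x}$ is a product of copies of $R$ permuted simply transitively by $\mfS_d$. Thus $Y\to X$ is an $\mfS_d$-torsor over $X^\circ$. If $X$ is reduced, then so is $C$, and hence so is $B_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moishezon}]
By \cite[Theorem 7.3]{Art70}, every Moishezon space is the analytification of a proper algebraic space $X$ over $\mbC$. Write $X=Y/G$ as in Theorem \ref{thm:main}. The scheme $Y$ is finite over $X$, hence proper. Analytification of coherent sheaves is exact, so it preserves invariants, and $X^{\mathrm{an}}=Y^{\mathrm{an}}/G$.
\end{proof}

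\subsection{Quasi-compact spaces}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Assume first that $X$ is defined over $\mbQ$. By Theorem \ref{thm:approx}, there is an affine morphism $X\to X_0$ to a Noetherian stack over $\mbQ$. Write $X_0=Y_0/G$ as in Theorem \ref{thm:main}. Then $Y=Y_0\times_{X_0}X$ is affine over $Y_0$, so it is a scheme. Over $\mbQ$ invariants commute with base change, and thus $X=Y/G$.

Now assume that $X$ has affine diagonal. By Theorem \ref{thm:approx}, there is an affine morphism $f\colon X\to X_0$, where $X_0$ is of finite presentation over $\mbZ$ and has affine diagonal. Apply Section \ref{s:measures} to $X_0$, and let $N$, $D$, and $\varepsilon$ be as in Proposition \ref{prop:module}. Consider the $G$-equivariant map of quasi-coherent sheaves
\[
f^*B_N\to\sHom_{\mcO_X}(f^*D,\mcO_X),\qquad b\mapsto\big(z\mapsto(f^*\varepsilon)(bz)\big).
\]
Its kernel is a $G$-stable ideal, so its image $B$ is a finite $\mcO_X$-algebra with an action of $G$. Coinvariants commute with $f^*$, and so $f^*\varepsilon$ induces an isomorphism $(f^*D)_G\simeq\mcO_X$. Hence
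\[
B^G\subseteq\sHom(f^*D,\mcO_X)^G=\sHom((f^*D)_G,\mcO_X),
\]
and the right hand side is free of rank one with generator $f^*\varepsilon$. This generator is the image of $1$, and therefore $\mcO_X\to B^G$ is an isomorphism. Finally, $Y=\Spec_XB$ is closed in $Y_N\times_{X_0}X$. Thus it is affine over the scheme $Y_N$, and so it is a scheme.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}]
Let $f\colon X\to X_0$ be as in the second part of the previous proof. By Corollary \ref{cor:limit}, the map $\varepsilon\colon D_N\to\mcO_{X_0}$ is surjective for $N\gg0$. This means that $\mcO_{X_0}\to B_N$ has a linear retraction \'etale locally on $X_0$, a property which is preserved by base change. Hence we can take $Y=Y_N\times_{X_0}X$.
\end{proof}

\subsection{Counterexamples}
We use the following consequence of \cite[Th\'eor\`eme 18.5.11]{EGA}, obtained by applying it to an affine neighbourhood: if $Y$ is a scheme which is quasi-finite over a henselian Noetherian local ring $R$ and $y$ is a point of the closed fibre, then $\Spec\mcO_{Y,y}$ is open in $Y$ and finite over $R$. In particular, $\mcO_{Y,y}$ is strictly henselian when $R$ is.

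\begin{proof}[Proof of Theorem \ref{thm:counter}]
We split the proof into three steps.

\medskip
\noindent\textbf{Step 1.} We construct $X_0$.

Let $\Gamma=\mbZ/p\mbZ$ act on $V=\mbP^1_k\times\mbP^1_k$ by $(t_1,t_2)\mapsto(t_1+1,t_2+1)$. The action fixes $v=(\infty,\infty)$ and is free on $V^\circ=V\setminus\{v\}$. Let $W=V/\Gamma$, let $w\in W$ be the image of $v$, and set $W^\circ=W\setminus\{w\}$. Let $R\subseteq R'$ be the completed local rings of $W$ at $w$ and of $V$ at $v$. They are normal of dimension two, and $V\times_W\Spec R=\Spec R'$. Denote by $\Omega$ the punctured spectrum of $R$.

We recall the standard fact that there is no $R$-linear map $\varphi\colon R'\to R$ with $\varphi(1)=1$. Indeed, $\Spec R'$ is finite \'etale over $\Omega$, so $\varphi=\Tr(c\,\cdot)$ for a function $c$ on the punctured spectrum of $R'$, and $c\in R'$ by normality. But $\Gamma$ acts trivially on the residue field of $R'$, so the image of $\Tr(c)=\sum_{\gamma\in\Gamma}\gamma(c)$ in that field is zero.

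Let $V'$ be the scheme obtained by gluing $p$ copies of $V$, indexed by $\Gamma$, along $V^\circ$. Let $\Gamma$ act on $V'$ by acting on $V$ and simultaneously translating the index. This action is free, and so $X_1=V'/\Gamma$ is a smooth algebraic space containing $W^\circ$ as an open subspace. Any of the copies of $V$ gives an \'etale surjection $V\to X_1$. There is a quasi-finite morphism $X_1\to W$ which is an isomorphism over $W^\circ$. It is universally closed, since $V\to W$ is finite and $V\to X_1$ is surjective. We define $X_0$ by gluing $X_1$ and $W$ along $W^\circ$.

\medskip
\noindent\textbf{Step 2.} Let $\pi\colon Y\to X_0$ be a finite morphism from a scheme, and write $\pi^{-1}(W)\times_W\Spec R=\Spec A$. We show that $R\to A$ has no $R$-linear retraction. This implies (1), because a pure finite extension of Noetherian rings splits.

The scheme $Y_1=\pi^{-1}(X_1)\times_W\Spec R$ is quasi-finite and universally closed over $R$. Its restriction $Y_\Omega$ to $\Omega$ coincides with that of $\Spec A$, and so it is finite over $\Omega$. Every point of $Y_1$ specialises to a point $y$ of the closed fibre. Hence $Y_1$ is covered by the finitely many open subschemes $\Spec\mcO_{Y_1,y}$, which are finite over $R$ and strictly henselian. The map from each of them to $X_1$ lifts to $V$, which gives an $R$-morphism $\Spec\mcO_{Y_1,y}\to\Spec R'$.

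The intersections of these open subschemes with $Y_\Omega$ are finite over $\Omega$, hence also closed in $Y_\Omega$. Therefore $Y_\Omega$ is a disjoint union of open subschemes each of which admits an $R$-morphism to $\Spec R'$. We obtain an $R$-algebra map $R'\to\Gamma(Y_\Omega,\mcO)$. A retraction $A\to R$ would induce an $R$-linear map
\[
R'\to\Gamma(Y_\Omega,\mcO)\to\Gamma(\Omega,\mcO)=R
\]
sending $1$ to $1$, which is impossible by Step 1.

\medskip
\noindent\textbf{Step 3.} We construct $X$ and prove (2).

Let $M$ be the injective hull of the residue field of $R$. We regard it as a quasi-coherent sheaf on $X_0$ supported at the closed point $w$, and set
\[
X=\Spec_{X_0}(\mcO_{X_0}\oplus M),
\]
where $M$ is an ideal of square zero. Suppose that $X=Y/G$ for a scheme $Y$. Then $Y=\Spec_{X_0}B$ for an integral $\mcO_{X_0}$-algebra $B$ containing $\mcO_{X_0}\oplus M$. The algebra $B$ is the filtered union of its coherent subalgebras $B_\lambda$. Since the limit $Y$ of the $\Spec_{X_0}B_\lambda$ is a scheme, so is $\Spec_{X_0}B_\lambda$ for some $\lambda$ (\cite[Theorem C(iii)]{Ryd15}). Let $A$ be the finite $R$-algebra attached to this scheme in Step 2.

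The injection $M\to B$ factors through $B_\lambda\otimes M$, and so $M\to A\otimes_RM$ is injective. Applying the exact functor $\Hom_R(-,M)$ and using $\Hom_R(M,M)=R$, we see that evaluation at $1$ is a surjection $\Hom_R(A,R)\to R$. This contradicts Step 2.
\end{proof}

\begin{example}\label{ex:irreducible}
Let $k$ be an algebraically closed field and let $U=\Spec k[[t_1,t_2]]/(t_1t_2)$. Let $X$ be the quotient of $U$ by the \'etale equivalence relation which exchanges $t_1$ and $t_2$ away from the closed point. This is a reduced and irreducible Noetherian algebraic space, and it is quasi-finite over $k[[t]]$ via $t=t_1+t_2$. We claim that if $X=Y/G$ for a scheme $Y$ finite over $X$, then $Y$ is reducible.

Suppose that $Y$ is irreducible. Its local rings at the points of the closed fibre are strictly henselian and have irreducible spectra. The scheme $Y\times_XU$ is finite over $U$, so its connected components are local schemes. It is also \'etale over $Y$, so each component is the spectrum of one of the above local rings, and hence irreducible. The group $G$ permutes the components transitively, because the quotient $U$ is connected. Thus each of them surjects onto $U$, which is absurd since $U$ is reducible.
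\end{example}

\end{document}
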